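\documentclass[reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\av}[1]{\big\langle #1\big\rangle}
\DeclareMathOperator{\dv}{div}

\allowdisplaybreaks
\numberwithin{equation}{section}

\begin{document}

\title[The variation of the heat flow and Poisson maximal operators]{On the variation of the heat flow and Poisson maximal operators in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the heat flow and Poisson maximal operators satisfy the endpoint gradient bound on $W^{1,1}(\R^d)$ and on $BV(\R^d)$ in every dimension. More generally, we determine the best constant in the $L^p$-gradient inequality up to absolute factors, for all $1\le p\le\infty$ and all $d\ge1$. It is of order $\sqrt{\min\{d,p'\}}$ for the heat flow and of order $\log(1+\min\{d,p'\})$ for the Poisson kernel. We also show that, when $d\ge2$, the exponents $p=2$ and $p=\infty$ found by Carneiro and Svaiter are the only ones for which the heat flow inequality holds with constant one.
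\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
A nonnegative, radially decreasing kernel $\varphi$ of unit mass on $\R^d$ generates, through its dilates $\varphi_t=t^{-d}\varphi(\cdot/t)$, the maximal operator $\mc{M}_\varphi f=\sup_{t>0}|f|*\varphi_t$. No single average increases the $L^p$-norm of the gradient, and one asks how much is lost in taking the supremum. That is, one looks for the best constant in
\begin{equation}\label{grad}
\|\nabla \mc{M}_\varphi f\|_p\le C\,\|\nabla f\|_p .
\end{equation}
For $p>1$ the argument of Kinnunen \cite{Ki} gives $|\nabla\mc{M}_\varphi f|\le \mc{M}_\varphi|\nabla f|$. Hence \eqref{grad} holds with the $L^p$-norm of $\mc{M}_\varphi$, which blows up as $p\to1$.

For the Hardy--Littlewood operator, the case $p=1$ is a question of Haj\l asz and Onninen \cite{HO}. On the line, the bound is due to Tanaka \cite{Ta} and Aldaz and P\'erez L\'azaro \cite{AP} for the uncentered operator, and to Kurka \cite{Ku} for the centered one. In higher dimensions, Luiro \cite{Lu} treated the uncentered operator on radial functions and Weigt \cite{We} treated uncentered cubes. Very recently the centered case was settled in the plane by OpenAI \cite{OA}. Long \cite{Lo} extended that proof to all dimensions, to convex bodies with $C^{1,\theta}$ boundary, and to some further compactly supported kernels. Carneiro and Weigt \cite{CW} conjecture that \eqref{grad} holds at $p=1$ for every $\varphi$, with a constant depending only on $d$. They prove this for radially decreasing functions and for radial characteristic functions, with a constant of order $\sqrt d\log d$, and show that the Hardy--Littlewood operator attains this order.

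The Gauss and Poisson kernels were singled out by Carneiro and Svaiter \cite{CS}. They proved \eqref{grad} with $C=1$ when $d=1$ and $1\le p\le\infty$, and when $d\ge2$ and $p\in\{2,\infty\}$. Their method was carried over to other equations in \cite{CFS,BES}. For these two kernels and $d\ge 2$, the endpoint $p=1$ is known for radial functions, by Carneiro and Gonz\'alez-Riquelme \cite{CGR}; see also \cite{PPSS} for Hardy--Sobolev data. To our knowledge it has remained open for general functions.

Here we prove the endpoint bound for both kernels, and we find the order of the best constant in \eqref{grad} simultaneously in $p$ and $d$.

\section{Main results}

We write $A\lesssim B$ if $A\le CB$ for an \emph{absolute} constant $C$, in particular one independent of $p$ and $d$. We write $A\simeq B$ if $A\lesssim B\lesssim A$. As usual, $p'=p/(p-1)\in[1,\infty]$, and $V(f)$ is the total mass of the distributional gradient of $f$.

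\subsection{Heat flow maximal operator}
Let
$$K_t(x)=(4\pi t)^{-d/2}e^{-|x|^2/4t},\qquad u^*=\sup_{t>0}\,|u_0|*K_t .$$
Denote by $\bH(p,d)$ the least constant such that, for every $u_0\in W^{1,p}(\R^d)$, the function $u^*$ is weakly differentiable and $\|\nabla u^*\|_p\le \bH(p,d)\,\|\nabla u_0\|_p$.

\begin{theorem}\label{thm_heat}
Let $d\ge1$ and $1\le p\le\infty$.
\begin{itemize}
\item[(i)] We have
$$\bH(p,d)\simeq\sqrt{\min\{d,p'\}}.$$
In particular, if $u_0\in W^{1,1}(\R^d)$ then $u^*\in W^{1,1}_{\rm loc}(\R^d)$ and $\|\nabla u^*\|_1\lesssim\sqrt d\,\|\nabla u_0\|_1$.
\item[(ii)] If $u_0\in BV(\R^d)$ then $V(u^*)\lesssim \sqrt d\;V(u_0)$.
\item[(iii)] Let $d\ge2$. Then $\bH(p,d)\le1$ if and only if $p=2$ or $p=\infty$.
\end{itemize}
\end{theorem}

The $L^p$-norm of the heat flow maximal operator is comparable to $p'$ \cite{CiW}. Thus (i) improves on Kinnunen's argument for $p>1$ as well.

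\subsection{Poisson maximal operator}
Let
$$P_y(x)=\frac{\Gamma(\frac{d+1}2)}{\pi^{(d+1)/2}}\,\frac{y}{(|x|^2+y^2)^{(d+1)/2}},\qquad u^\star=\sup_{y>0}\,|u_0|*P_y,$$
and define $\bP(p,d)$ in the same way, with $u^\star$ in place of $u^*$.

\begin{theorem}\label{thm_poisson}
Let $d\ge1$ and $1\le p\le\infty$.
\begin{itemize}
\item[(i)] We have
$$\bP(p,d)\simeq\log\big(1+\min\{d,p'\}\big).$$
In particular, if $u_0\in W^{1,1}(\R^d)$ then $u^\star\in W^{1,1}_{\rm loc}(\R^d)$ and $\|\nabla u^\star\|_1\lesssim\log(1+d)\,\|\nabla u_0\|_1$.
\item[(ii)] If $u_0\in BV(\R^d)$ then $V(u^\star)\lesssim\log(1+d)\,V(u_0)$.
\end{itemize}
\end{theorem}

These theorems confirm the conjecture of \cite{CW} for the Gauss and Poisson kernels. We do not treat general kernels. We also do not find the exact values of the constants, nor the set of $p$ for which $\bP(p,d)\le1$.

\subsection{Strategy}
We differentiate in a random direction $g$. A counting argument for level curves (Lemma \ref{lem_count}) reduces the problem to constructing a cutoff of bounded weighted variation in the upper half-space. This cutoff must separate the region where the extension of $u_0$ increases steeply along $g$ from the region where it decreases. The natural estimates for the direction of the gradient are only quadratic. To obtain linear ones we give the cutoff a memory: going from large to small scales, it changes state only after the direction has turned by a definite amount.

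Choosing directions scale by scale, and paying for their changes with the loss of mass of the averaged gradient, is also the principle of the direction histories in \cite{OA,Lo}. Older relatives are Doob's upcrossing inequality and the $\varepsilon$-approximation theorem of Varopoulos and Garnett \cite[Chapter VIII]{Ga}. Our constructions are different, and no result from these works is used. The lower bounds come from the unit ball, which is the test case in \cite{CW}.

\section{Reductions and common tools}

The symbols $\nabla$ and $\Delta$ refer to the variable $x$, and $\partial_g=g\cdot\nabla$. Matrices carry the Hilbert--Schmidt norm. An unadorned $\int$ is taken over $\R^d$, and $v(t)$ means $v(\cdot,t)$.

\subsection{Two truncated estimates}
Let $T_t$ be convolution with $\mathsf k_t$, where $\mathsf k_t=K_t$ or $\mathsf k_t=P_t$. Fix a nonzero $f\in C_c^\infty(\R^d)$ and an integer $n\ge1$, and put
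$$u(x,t)=T_tf(x),\qquad M=M_nf=\max_{2^{-n}\le t\le 2^n}u(t).$$
A maximum of $u(t)$ over a compact set of times is Lipschitz. Wherever it is differentiable, its gradient equals $\nabla u(x,t)$ for every maximizing $t$.

Fix $\lambda>0$ and $\varepsilon\in[0,1]$, with $\varepsilon=0$ for the heat flow. Define
$$F=(\lambda,\nabla u,\varepsilon u_t)\in\R^{d+2},\qquad N=|F|,$$
so that $F(t)=T_tF(0)$. For a scalar or vector function $v$ whose first component is at least $\lambda$, let
$$\mc{E}(v)=\int\Phi(v),\qquad \Phi(\xi)=|\xi|\log(|\xi|/\lambda).$$
On the half-space in which $v$ takes its values,
\begin{equation}\label{hess}
\nabla^2\Phi(\xi)\ge|\xi|^{-1}I .
\end{equation}
In particular $\mc{E}(T_tv)\le\mc{E}(v)$. Finally, set
$$\mm=\int\big(N(0)-\lambda\big),\qquad \ee=\mc{E}(N(0)),$$
and note that $0<\mm\le\ee<\infty$.

\begin{proposition}\label{prop_heat}
For the heat flow,
$$\int\big(|\nabla M|-\lambda\big)_+\lesssim\min\big\{\sqrt d\,\mm,\ \sqrt{\mm\ee}\big\}.$$
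\end{proposition}

\begin{proposition}\label{prop_poisson}
For the Poisson kernel and every integer $L\ge2$,
$$\int\big(|\nabla M|-\lambda\big)_+\lesssim L\,\mm+2^{-L/2}\min\big\{d^3\,\mm,\ \varepsilon^{-3}\ee\big\}.$$
\end{proposition}

These are proved in Sections \ref{sec_heat} and \ref{sec_poisson}.

\begin{proof}[Proof of the upper bounds in Theorems \ref{thm_heat} and \ref{thm_poisson}]
Let $\kappa=\min\{d,p'\}$. Put $B=\sqrt\kappa$ for the heat flow and $B=\log(1+\kappa)$ for the Poisson kernel. The case $p=\infty$ is in \cite{CS}. For $p<\infty$ we first show that
\begin{equation}\label{smooth}
\|\nabla M\|_p\lesssim B\,\|\nabla f\|_p .
\end{equation}

We have $|\nabla M|\le\sup_tT_t|\nabla f|$. By Stein's theorem \cite[Chapter III]{St}, the maximal operator of a symmetric diffusion semigroup is bounded on $L^{3/2}$ with an absolute constant. Interpolation with $L^\infty$ gives \eqref{smooth} for $p\ge3/2$.

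For $p<3/2$ take $L=\lceil 8\log_2(1+\kappa)\rceil$. If $p=1$, take $\varepsilon=0$ and let $\lambda\to0$. If $1<p<3/2$, take $\varepsilon=0$, except for the Poisson kernel with $p'<d$, where we take $\varepsilon=1/p'$. The vector of Riesz transforms has norm at most $2(q-1)$ on $L^q$ for $q\ge2$ \cite{BW}. By duality $\|(-\Delta)^{1/2}f\|_p\le2p'\|\nabla f\|_p$. So in all cases $r=(N(0)^2-\lambda^2)^{1/2}$, which does not depend on $\lambda$, satisfies $\|r\|_p\le3\|\nabla f\|_p$.

The integrands of $\mm$ and $\ee$ are $\lesssim r^2/\lambda$ where $r\le\lambda$. Where $r>\lambda$, they are $\lesssim r$ and $\lesssim r(1+\log(r/\lambda))$ respectively. Hence
$$\int_0^\infty\lambda^{p-2}\,\mm\dd\lambda\lesssim p'\,\|\nabla f\|_p^p,\qquad \int_0^\infty\lambda^{p-2}\,\ee\dd\lambda\lesssim (p')^2\,\|\nabla f\|_p^p .$$
Also $\int_0^\infty\lambda^{p-2}(s-\lambda)_+\dd\lambda\simeq p's^p$. Integrating the propositions against $\lambda^{p-2}\dd\lambda$, with Cauchy--Schwarz for $\sqrt{\mm\ee}$, gives $\|\nabla M\|_p^p\lesssim B\|\nabla f\|_p^p$. This implies \eqref{smooth}.

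Now let $u_0\in W^{1,p}$ or $u_0\in BV$. Choose nonnegative $f_j\in C_c^\infty$ converging to $|u_0|$ in $W^{1,p}$ in the first case, and in $L^1$ with $\|\nabla f_j\|_1\to V(|u_0|)\le V(u_0)$ in the second. For fixed $n$ we have $M_nf_j\to M_n|u_0|$ uniformly. The functions $M_n|u_0|$ increase to the maximal function, which is locally integrable because $u_0\in L^q$ for some $q>1$. Thus a diagonal sequence $M_nf_{j(n)}$ converges to the maximal function in $L^1_{\rm loc}$, and the bounds follow from \eqref{smooth} by lower semicontinuity.

It remains to prove weak differentiability when $u_0\in W^{1,1}$. In that case the quantity $\mm$ associated with $f_j$ tends to $0$ as $\lambda\to\infty$, uniformly in $j$. By the propositions, the gradients $\nabla M_nf_j$ are uniformly integrable. By the Dunford--Pettis theorem, their distributional limit is a function.
\end{proof}

\subsection{A counting lemma}
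A \emph{peak} of a finite sequence of real numbers is a maximal run of consecutive equal terms whose neighboring terms, if any, are smaller.

\begin{lemma}\label{lem_count}
Let $v_0,\dots,v_J$ and $\chi_0,\dots,\chi_J$ be bounded Lipschitz functions on $\R^d$, with $\chi_j\ge0$. Let $g\in\R^d\setminus\{0\}$ and $h_j=\partial_gv_j-\lambda$. Let $E_j$ be disjoint measurable sets such that $v_j=\max_iv_i$ on $E_j$. Let $Z_j$ be the set of $x$ for which $j$ lies in a peak of $(v_i(x))_i$. Then
\begin{align*}
\sum_j&\int_{E_j}\chi_j(h_j)_+\le\sum_j\int_{Z_j}\chi_j(h_j)_-+\int\big(\chi_0|h_0|+\chi_J|h_J|\big)\\
&+\sum_{j=1}^J\int\Big[\big(|\partial_g\chi_j|+|\partial_g\chi_{j-1}|\big)|v_j-v_{j-1}|+|\chi_j-\chi_{j-1}|\big(|h_j|+|h_{j-1}|\big)\Big].
\end{align*}
\end{lemma}

\begin{proof}
By Fubini's theorem we may work on a line $x_0+sg$ and regard everything as a function of $s$. Put $w_j=v_j-\lambda s$, so that $w_j'=h_j$ and $w_j\to\mp\infty$ as $s\to\pm\infty$. Add the rows $w_{-1}=w_0$ and $w_{J+1}=w_J$, and put $\chi_j=0$ for $j\notin[0,J]$. Define $\chi$ on $\R^2$ by $\chi(s,j)=\chi_j(s)$ and linear interpolation in the second variable.

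Lipschitz functions map null sets and their own critical sets to null sets, and $w_i'=w_j'$ a.e.\ on $\{w_i=w_j\}$. So almost every level $\alpha$ has the following property: at any point, all the $w_j$ that take the value $\alpha$ are differentiable, with a common nonzero derivative. For such $\alpha$ the sets $\{w_j=\alpha\}$ are finite, and
$$\Omega=\bigcup_{j=-1}^{J+1}\{w_j\ge\alpha\}\times\big[j-\tfrac12,j+\tfrac12\big]$$
is a finite union of nondegenerate closed rectangles, some of them unbounded to the left. No two of them meet only at a corner.

Suppose that $a\in E_j$, $w_j(a)=\alpha$ and $w_j'(a)>0$. Then every $w_i$ is smaller than $\alpha$ just to the left of $a$. Hence the component $\Omega_a$ of $\Omega$ containing $(a,j)$ is compact, with least abscissa $a$. In particular, different pairs $(a,j)$ give different components.

Let $b$ be the greatest abscissa of $\Omega_a$, and choose an integer $i$ with $(b,i)\in\Omega_a$. Then $w_i(b)=\alpha$ and $w_i'(b)<0$. Moreover $i$ lies in a peak at $b$, since otherwise $\Omega_a$ would extend beyond $b$. The outer boundary of $\Omega_a$ is a simple closed polygon through $(a,j)$ and $(b,i)$. So $\chi_j(a)-\chi_i(b)$ is at most the variation of $\chi$ along $\partial\Omega_a$. Summing,
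$$\sum_j\ \sum_{\substack{a\in E_j:\ w_j(a)=\alpha\\ w_j'(a)>0}}\chi_j(a)\le\sum_j\ \sum_{\substack{b\in Z_j:\ w_j(b)=\alpha\\ w_j'(b)<0}}\chi_j(b)+\operatorname{Var}_{\partial\Omega}\chi .$$
Considering horizontal and vertical edges separately, the last term is at most
$$\frac12\sum_j\int_{\{\alpha\text{ is between }w_{j-1},\,w_j\}}|\chi_j'+\chi_{j-1}'|\dd s+\frac12\sum_j\sum_{w_j(s)=\alpha}\big(|\chi_{j+1}-\chi_j|+|\chi_j-\chi_{j-1}|\big)(s).$$
Now integrate in $\alpha$ and use the area formula.
\end{proof}

\subsection{A weight and a random direction}
Let $\omega$ be the probability measure $\frac14s^{-3/4}\dd s$ on $(0,1)$. Define
$$U(t)=\int_0^1T_{t-st}N(st)\dd\omega(s),\qquad W(t)=T_{t/2}U(t/2),\qquad\Theta=\frac FW,$$
and
$$\Xi(x,z,t)=\frac{F(z,t/2)}{U(z,t/2)}-\Theta(x,t).$$

\begin{lemma}\label{lem_weight}
The following hold for both semigroups.
\begin{itemize}
\item[(a)] $\lambda\le N(t)\le U(t)\le W(t)\le T_tN(0)$. In particular $|\Theta|\le1$.
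\item[(b)] If $Z\in\{U,W\}$ and $0<s<t$, then $Z(t)\le T_{t-s}Z(s)\le(t/s)^{1/4}Z(t)$.
\item[(c)] $\sum_{k\in\Z}\int(W-N)(2^kt)\lesssim\mm$ for every $t>0$. Consequently $\int_0^\infty\int(W-N)\dd x\dd t/t\lesssim\mm$.
\item[(d)] $\int\mathsf k_{t/2}(x-z)\,U(z,t/2)\,|\Xi(x,z,t)|^2\dd z\le2(W-N)(x,t)$.
\end{itemize}
\end{lemma}

\begin{proof}
By the triangle inequality, $s\mapsto T_{t-s}N(s)$ is nonincreasing on $[0,t]$. This gives (a) and the first inequality in (b) for $U$. The second follows from
$$t^{1/4}U(t)=\frac14\int_0^tT_{t-r}N(r)\,r^{-3/4}\dd r .$$
Applying $T_{t/2}$ to (b) for $U$ at the times $s/2$ and $t/2$ gives (b) for $W$.

The function $\nu(t)=\int(N(t)-\lambda)$ is nonincreasing with values in $[0,\mm]$, and $\int(W-N)(t)=\int_0^1(\nu(st/2)-\nu(t))\dd\omega(s)$. So the sum in (c) is at most $\mm\int_0^1(2+\log_2(1/s))\dd\omega(s)$.

In (d), the measure $\mathsf k_{t/2}(x-z)U(z,t/2)\dd z$ has mass $W(x,t)$, and $\Theta(x,t)$ is the mean of $F/U$ with respect to it. Since $|F/U|\le1$, the integral is at most $W(1-|\Theta|^2)\le2(W-N)$.
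\end{proof}

From now on $g$ is a standard Gaussian vector in $\R^d$, and $\E$ is the expectation in $g$. For $\xi=(\xi_0,\xi',\xi_{d+1})\in\R\times\R^d\times\R$ let $\ell(\xi)=g\cdot\xi'-\xi_0$. For any $\xi$ and any $d\times d$ matrix $S$,
\begin{equation}\label{moments}
\E\,\ell(\xi)^2\le|\xi|^2,\qquad \E\,(g\cdot Sg)^2\le(\operatorname{tr}S)^2+2|S|^2 .
\end{equation}
We put
$$h=\ell(F)=\partial_gu-\lambda,\qquad\sigma=\ell(\Theta)=h/W,\qquad X=(|\partial_gu|-\lambda)_+ .$$
Then $h_+\le X\le\min\{|\partial_gu|,|\partial_gu|^2/\lambda\}$, and therefore
\begin{equation}\label{X}
(\E X^2)^{1/2}\lesssim\min\big\{|\nabla u|,|\nabla u|^2/\lambda\big\}\lesssim N-\lambda .
\end{equation}

\section{Proof of Proposition \ref{prop_heat} - Heat kernel}\label{sec_heat}

\subsection{Preliminaries}
Let $A=\min\{\sqrt d,\sqrt{\ee/\mm}\}\ge1$, $t_0=2^{-n}$ and $t_1=2^n$. We must prove a bound of order $A\mm$. The symbol $\iint$ denotes integration over $\R^d\times(0,\infty)$, or over $\R^d\times[t_0,t_1]$ when the integrand is defined only there. We abbreviate
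$$\av{v}=\E\iint v\,W\dd x\dd t .$$
Since $\lambda>0$, the functions $F,N,U,W$ are smooth. Up to additive constants they are Schwartz functions of $x$, locally uniformly in $t>0$. This justifies the integrations by parts below. By Lemma \ref{lem_weight}(a) and (b),
\begin{equation}\label{D}
D:=\Delta W-W_t\quad\text{satisfies}\quad0\le D\le\frac W{4t},\qquad\iint D\le\mm .
\end{equation}

The functions $U$ and $W$ are subsolutions of the heat equation, and $F$ is a solution. At every time, the value of $\mc{E}$ on each of them lies in $[0,\ee]$. Differentiating these values in $t$ and using \eqref{hess}, we get
\begin{equation}\label{fisher}
\iint\Big(\frac{|\nabla F|^2}{N}+\frac{|\nabla U|^2}{U}+\frac{|\nabla W|^2}{W}\Big)\le3\ee .
\end{equation}

For a unit vector $e$ we have $\int(\partial_eK_t)^2/K_t=1/(2t)$. By Cauchy--Schwarz it follows that
\begin{equation}\label{smoothing}
(T_tv)^2\le T_t(v^2),\qquad 2t\,|\nabla T_tv|^2\le T_t(v^2).
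\end{equation}

Fix a smooth function $\tau:\R\to[0,1]$ supported in $(1,4)$ and equal to $1$ on $[2,3]$. Define
$$\theta=\tau(\sigma),\qquad\vartheta(t)=T_t\,\theta(2t).$$
Then $\theta(t)$ has compact support, $W\theta\le X$, and $|\nabla\vartheta|\le t^{-1/2}$.

\begin{lemma}[Quadratic estimates]\label{lem_quad}
We have
\begin{gather}
\av{|\nabla\Theta|^2+|\nabla\theta|^2+|\nabla\vartheta|^2+t|\nabla^2\vartheta|^2+t^{-1}(\theta-\vartheta)^2}\lesssim\mm,\label{quad1}\\
\av{(\partial_g\theta)^2+(\partial_g\vartheta)^2+t|\nabla\partial_g\vartheta|^2+t(\Delta\vartheta)^2}\lesssim A^2\mm .\label{quad2}
\end{gather}
\end{lemma}

\begin{proof}
A direct computation gives
$$(\partial_t-\Delta)\frac{N^2}W=-2W|\nabla\Theta|^2+|\Theta|^2D .$$
Since $|N^2/W-\lambda|\le W-\lambda$, integration yields $2\av{|\nabla\Theta|^2}\le3\mm$. By \eqref{moments}, $\E|\nabla\theta|^2\lesssim|\nabla\Theta|^2$. The next two terms in \eqref{quad1} are handled by \eqref{smoothing} and the inequality $T_tW(t)\le2W(2t)$.

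For the last term, \eqref{moments} gives
$$\E(\theta-\vartheta)^2(x,t)\lesssim\int K_t(x-z)\,|\Theta(x,t)-\Theta(z,2t)|^2\dd z .$$
Multiply by $W(x,t)$, expand the square and integrate in $x$ first. Using $|\Theta|\le1$ and $T_tF(t)=F(2t)$, the result is at most
$$2\int\big(T_tW(t)-(W|\Theta|^2)(2t)\big)\le2\int\big(W(t)-W(2t)\big)+4\int(W-N)(2t).$$
The function $t\mapsto\int(W(t)-\lambda)$ is nonincreasing with values in $[0,\mm]$. Together with Lemma \ref{lem_weight}(c), this shows that the integral of the right side against $\dd t/t$ is $\lesssim\mm$. So \eqref{quad1} holds.

Next, let $Y$ be a rapidly decreasing vector field, possibly random, with $|Y|\le1$ and $\av{|\nabla Y|^2}\lesssim\mm$. We claim that
\begin{equation}\label{div}
\av{(\dv Y)^2}\lesssim A^2\mm .
\end{equation}
The bound $d\,\mm$ is clear. On the other hand, integration by parts gives
$$\int W(\dv Y)^2=\int W\operatorname{tr}\big((\nabla Y)^2\big)+\int\nabla W\cdot\big((Y\cdot\nabla)Y-Y\dv Y\big).$$
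Hence $\int W(\dv Y)^2\lesssim\int W|\nabla Y|^2+\int|\nabla W|^2/W$, and \eqref{fisher} gives the bound $\ee$. This proves \eqref{div}.

Take $Y=\nabla u/W$. By \eqref{moments} we have $\E(\partial_g\sigma)^2\lesssim(\dv Y)^2+|\nabla\Theta|^2$, which bounds the first term in \eqref{quad2}. The next two follow from it by \eqref{smoothing}, as before. The last one is \eqref{div} with $Y=\sqrt t\,\nabla\vartheta$.
\end{proof}

\begin{lemma}[Time derivatives]\label{lem_time}
For each $g$, let $\phi$ be a bounded Lipschitz function on $\R^d\times[t_0,t_1]$, depending measurably on $g$.
\begin{itemize}
\item[(i)] $\E\iint|\phi\,u_t|\lesssim\av{t^{-1/2}|\phi|+|\nabla\phi|}$.
\item[(ii)] Let $R=W/t+|W_t|+W|\Theta_t|+W|\theta_t|$. If $|\phi|\le3$ and $\av{\phi^2/t+|\nabla\phi|^2}\lesssim\mm$, then
$$\E\iint\phi^2\,\frac{u_t^2}W\lesssim\mm\qquad\text{and}\qquad\E\iint\phi^2R\lesssim A\mm .$$
\end{itemize}
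\end{lemma}

\begin{proof}
Write $K=K_{t/2}(\cdot-z)$. For bounded Lipschitz $v$ and a unit vector $e$ we have
\begin{align}
\int|v|\,|\partial_eK|&\lesssim\int\big(t^{-1/2}|v|+|\nabla v|\big)K,\label{G1}\\
\int v^2\Big(\frac{(\partial_eK)^2}K+\frac{|\Delta K|}{\sqrt d}\Big)&\lesssim\int\big(t^{-1}v^2+|\nabla v|^2\big)K.\label{G2}
\end{align}
To see this, rescale to the standard Gaussian measure $\gamma$ and take $e=e_1$. Let $c(s)=\max\{-1,\min\{s,1\}\}$. Then $|x_1|\le1+x_1c(x_1)$ and $\int|v|\,x_1c(x_1)\dd\gamma=\int\partial_1(|v|\,c(x_1))\dd\gamma$, which gives \eqref{G1}. The logarithmic Sobolev inequality of Gross \cite{Gr}, in its dual form, states that
$$\int v^2\Psi\dd\gamma\le2\int|\nabla v|^2\dd\gamma+\Big(\int v^2\dd\gamma\Big)\log\int e^\Psi\dd\gamma .$$
Apply it with $\Psi=x_1^2/4$ and with $\Psi=\big||x|^2-d\big|/(4\sqrt d)$. In both cases $\int e^\Psi\dd\gamma\le3$; for the second, use $\int e^{s(|x|^2-d)}\dd\gamma\le e^{2ds^2}$ for $|s|\le1/4$. This gives \eqref{G2}.

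In the integrals in $z$ below, $U$ stands for $U(z,t/2)$, so that $W=\int KU\dd z$. We have $u_t=\int\nabla K\cdot\nabla u(z,t/2)\dd z$. Hence, for suitable unit vectors $e(z)$,
$$|u_t|\le\int|\partial_{e(z)}K|\,U\dd z,\qquad\frac{u_t^2}W\le\int\frac{(\partial_{e(z)}K)^2}K\,U\dd z .$$
Thus \eqref{G1} gives (i), and \eqref{G2} gives the first part of (ii).

Let $\Gamma=\Delta F-\Theta\Delta W=\int\Delta K\,U\,\Xi\dd z$. Then $W\Theta_t=\Gamma+\Theta D$ and $W\theta_t=\tau'(\sigma)(\ell(\Gamma)+\sigma D)$. By \eqref{D},
$$R\lesssim W/t+R',\qquad\text{where}\quad R'=|\Delta W|+|\Gamma|+|\ell(\Gamma)| .$$
We estimate $R'$ in two ways. First, $R'\lesssim\int|\Delta K|\,U\,(1+\ell(\Xi)^2)\dd z$, so
$$\E\,\phi^2R'\lesssim\int|\Delta K|\,U\,\big(\E\phi^2+|\Xi|^2\big)\dd z .$$
For fixed $z$, apply \eqref{G2} to $\phi$ and to $|\Xi(\cdot,z,t)|$. By Lemma \ref{lem_weight}(c), (d) and \eqref{quad1},
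$$\E\iint\phi^2R'\lesssim\sqrt d\,\av{\phi^2/t+|\nabla\phi|^2+(1-|\Theta|)/t+|\nabla\Theta|^2}\lesssim\sqrt d\,\mm .$$

Second, let $v$ be $U(t/2)$ or a component of $F(t/2)$. By Cauchy--Schwarz,
$$\int\frac{(\Delta T_{t/2}v)^2}{W(t)}\le\int\!\!\int\frac{(\nabla K\cdot\nabla v(z))^2}{K\,U}\dd z\dd x=\frac1t\int\frac{|\nabla v|^2}{U(t/2)} .$$
Since $\E(R')^2\lesssim|\Delta F|^2+|\Delta W|^2$, inequality \eqref{fisher} gives $\E\iint t(R')^2/W\lesssim\ee$. By Cauchy--Schwarz again, $\E\iint\phi^2R'\lesssim\sqrt{\mm\ee}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop_heat}}

\subsubsection*{Step 1: A cutoff with memory}
Fix a smooth $a:[0,1]\to[0,1]$ with $a=0$ on $[0,2/3]$ and $a(1)=1$, and let $b(s)=a(1-s)$. For each $g$, let $\chi$ be the bounded solution on $\R^d\times[t_0,t_1]$ of the linear backward problem
\begin{equation}\label{chi}
-\chi_t-\Delta\chi=\frac\rho t,\qquad\chi(t_1)=0,\qquad\rho=\mc{R}(\vartheta,\chi):=a(\vartheta)^2(1-\chi)-b(\vartheta)^2\chi .
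\end{equation}
The source $a(\vartheta)^2$ has compact support, so $\chi$ is smooth and rapidly decreasing. By the maximum principle, $0\le\chi\le1$. Since $ab=0$, we have $|\rho|=a(\vartheta)^2(1-\chi)+b(\vartheta)^2\chi\le1$. We claim that
\begin{equation}\label{budget}
\av{|\rho|/t}\lesssim\mm .
\end{equation}

Let $G=W(\theta-\frac12)$. Since $h$ solves the heat equation,
$$(\partial_t-\Delta)G=-W\tau''(\sigma)|\nabla\sigma|^2-\big(\tau(\sigma)-\sigma\tau'(\sigma)-\tfrac12\big)D .$$
Thus $\E\iint|(\partial_t-\Delta)G|\lesssim\mm$, by \eqref{D} and \eqref{quad1}. Test \eqref{chi} against $G$, and use $\chi G\le X$ and \eqref{X}. This gives
$$\av{\rho\,(\theta-\tfrac12)/t}=\E\int(\chi G)(t_0)+\E\iint\chi\,(\partial_t-\Delta)G\lesssim\mm .$$
By construction $\rho\,(\vartheta-\frac12)\ge|\rho|/6$. Hence $\rho\,(\theta-\frac12)\ge|\rho|/12-3(\theta-\vartheta)^2$, and \eqref{budget} follows from \eqref{quad1}.

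\subsubsection*{Step 2: Linear estimates}
Any spatial derivative $v$ of $\chi$, scalar or vector valued, solves an equation
$$-v_t-\Delta v+\frac{a(\vartheta)^2+b(\vartheta)^2}t\,v=\frac qt,\qquad v(t_1)=0 .$$
The potential is nonnegative, so $|v(t)|\le\int_t^{t_1}T_{s-t}|q(s)|\dd s/s$. By Lemma \ref{lem_weight}(b),
\begin{equation}\label{duhamel}
\av{t^{\beta}|v|}\le4\av{t^\beta|q|}\qquad\text{for }\beta\in\{-\tfrac12,0\}.
\end{equation}
The squares in \eqref{chi} ensure that $|\partial_\vartheta\mc{R}|\lesssim|\rho|^{1/2}$. The second derivatives of $\mc{R}$ are bounded, and $\partial^2_\chi\mc{R}=0$. Recalling that $|\nabla\vartheta|\le t^{-1/2}$, we find
\begin{align*}
v&=\nabla\chi:&|q|&\lesssim|\rho|^{1/2}|\nabla\vartheta|,\\
v&=\partial_g\chi:&|q|&\lesssim|\rho|^{1/2}|\partial_g\vartheta|,\\
v&=\Delta\chi:&|q|&\lesssim|\rho|^{1/2}|\Delta\vartheta|+|\nabla\vartheta|^2+|\nabla\chi|^2,\\
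v&=\nabla\partial_g\chi:&|q|&\lesssim|\rho|^{1/2}|\nabla\partial_g\vartheta|+|\partial_g\vartheta|\big(|\nabla\vartheta|+|\nabla\chi|\big)+t^{-1/2}|\partial_g\chi| .
\end{align*}
We use these in order, together with \eqref{duhamel}, Cauchy--Schwarz, \eqref{budget} and Lemma \ref{lem_quad}. The first line gives $|\nabla\chi|\lesssim t^{-1/2}$, and then
\begin{equation}\label{chi1}
\av{|\nabla\chi|^2}\lesssim\av{t^{-1/2}|\nabla\chi|}\lesssim\mm .
\end{equation}
The other three give $\av{t^{-1/2}|\partial_g\chi|+|\Delta\chi|+|\nabla\partial_g\chi|}\lesssim A\mm$. By \eqref{chi} and Lemma \ref{lem_time}(i),
\begin{equation}\label{chi2}
\av{|\chi_t|}+\E\iint|\partial_g\chi|\,|u_t|\lesssim A\mm .
\end{equation}

\subsubsection*{Step 3: Removing the exceptional set}
Define
$$\phi=(1-|\Theta|)+(1-\chi)\,a(\theta)+\chi\,b(\theta)\in[0,3].$$
This function is smooth, because $\Theta\ne0$. It satisfies
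$$\phi^2\lesssim(1-|\Theta|)+|\rho|+(\theta-\vartheta)^2,\qquad|\nabla\phi|\lesssim|\nabla\Theta|+|\nabla\theta|+|\nabla\chi| .$$
By Lemma \ref{lem_weight}(c), \eqref{quad1}, \eqref{budget} and \eqref{chi1}, Lemma \ref{lem_time}(ii) applies to $\phi$.

Fix a smooth $\eta:\R\to[0,1]$ that vanishes on $(-\infty,\frac1{10}]$ and equals $1$ on $[\frac15,\infty)$. Put
$$\zeta=\eta(\phi),\qquad\psi=\eta(\chi/2)\,(1-\zeta).$$
Since $\zeta$ and $\eta'(\phi)$ vanish where $\phi\le\frac1{10}$, we have
\begin{gather*}
|\partial_g\psi|\lesssim|\partial_g\chi|+\phi\,\big(|\partial_g\Theta|+|\partial_g\theta|\big),\\
W|\psi_t|+|(W\zeta)_t|+W\zeta/t\lesssim W|\chi_t|+\phi^2R .
\end{gather*}
Also $\max_tW\zeta\le\int_{t_0}^{t_1}(|(W\zeta)_t|+W\zeta/t)\dd t$, because $\log(t_1/t_0)\ge1$. So \eqref{chi2}, Lemmas \ref{lem_quad} and \ref{lem_time}, and Cauchy--Schwarz give
\begin{equation}\label{cost}
\E\iint\big(|\partial_g\psi|\,|u_t|+W|\psi_t|\big)+\E\int\max_{t_0\le t\le t_1}W\zeta\ \lesssim\ A\mm .
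\end{equation}

We need two pointwise properties. If $\theta=0$, then $\phi\ge\chi$ and hence $\psi=0$. Therefore
\begin{equation}\label{support}
\psi\text{ is supported in the compact set }\{W\le h\le4W\}.
\end{equation}
The second property is
\begin{equation}\label{capture}
(|\nabla u|-\lambda)_+\lesssim\E\,[\psi h_++W\zeta].
\end{equation}
To prove it, assume that $|\nabla u|>\lambda$. If $|\Theta|\le\frac45$, then $\zeta=1$ and we are done. Otherwise $|\nabla u|\ge N/\sqrt2\ge W/2$. Then $\sigma$ is Gaussian with mean in $[-1,0]$ and standard deviation in $[\frac12,1]$, so $\sigma\in[2,3]$ with probability $\gtrsim1$. On this event $\theta=1$ and $\phi\ge1-\chi$. Thus either $\zeta=1$, or $\chi>\frac45$ and $\psi=1-\zeta$. In both cases $\psi h_++W\zeta\ge W\ge|\nabla u|$.

\subsubsection*{Step 4: Conclusion}
Let $t_0=s_0<\dots<s_J=t_1$ be equally spaced. Apply Lemma \ref{lem_count} with $v_j=u(s_j)$ and $\chi_j=\psi(s_j)$, and with a partition $\{E_j\}$ of $\R^d$ that does not depend on $g$. Call the left side $\mc{I}_J$.

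By \eqref{support}, the integrals over $Z_j$ vanish and the boundary terms are at most $\int(X(t_0)+X(t_1))$. The remaining term is a Riemann sum of continuous, compactly supported functions. Hence, for each $g\ne0$,
$$\limsup_{J\to\infty}\mc{I}_J\le\int\big(X(t_0)+X(t_1)\big)+2\iint\big(|\partial_g\psi|\,|u_t|+4W|\psi_t|\big).$$
Since $\mc{I}_J\le|g|\int\max_{t_0\le t\le t_1}|\nabla u|$, the reverse Fatou lemma applies. With \eqref{X} and \eqref{cost} it gives $\limsup_J\E\,\mc{I}_J\lesssim A\mm$. By \eqref{capture} and \eqref{cost},
$$\limsup_{J\to\infty}\int\big(|\nabla\max_jv_j|-\lambda\big)_+\lesssim A\mm .$$
The functions $\max_jv_j$ are uniformly Lipschitz and converge uniformly to $M$. The proposition follows by lower semicontinuity. \qed

\section{Proof of Proposition \ref{prop_poisson} - Poisson kernel}\label{sec_poisson}

\subsection{Preliminaries}
We now write $y$ for the vertical variable. Directly from the formula for $P_y$,
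\begin{equation}\label{kernel}
y\mapsto\frac{P_y}y\ \text{ is decreasing},\qquad|\partial_yP_y|\le\frac dy\,P_y,\qquad|\nabla P_y(x)|\le\frac{(d+1)\,P_y(x)}{\max\{|x|,y\}} .
\end{equation}

\begin{lemma}\label{lem_ent}
Let $v$ be a bounded scalar or vector function whose first component is at least $\lambda$, and suppose that $v-(\lambda,0,\dots,0)$ is integrable. Then, for $0<r\le y$,
$$\frac{r^2}2\int\frac{|\nabla_{x,y}T_yv|^2}{T_y|v|}\le\mc{E}(v)-\mc{E}(T_rv).$$
\end{lemma}

\begin{proof}
Let $H(s)=\mc{E}(T_sv)$. For $0<s\le y$, harmonicity and \eqref{hess} give
$$H''(s)=\int\Delta_{x,s}\Phi(T_sv)\ge\int\frac{|\nabla_{x,s}T_sv|^2}{T_s|v|}\ge\int\frac{|\nabla_{x,y}T_yv|^2}{T_y|v|}.$$
The last step is the Cauchy--Schwarz inequality for $T_{y-s}$. Since $H'\le0$, we also have $\int_0^rsH''(s)\dd s\le\mc{E}(v)-H(r)$.
\end{proof}

Let $y_k=2^k$, $I_k=[y_k,y_{k+1}]$ and $T_{k,j}=T_{y_j-y_k}$ for $k\le j$. A subscript $k$ on a function of $(x,y)$ denotes its restriction to $y=y_k$.

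Put $Q=W+X$ and $Q(0)=N(0)+X(0)$. Then
$$Q\le W+|h|\le3Q,\qquad Q_j\le T_{k,j}Q_k,\qquad Q(y)\le T_yQ(0).$$
Let $\mm_g=\int(Q(0)-\lambda)$. The numbers $\delta_k=\int(T_{k,k+1}Q_k-Q_{k+1})\ge0$ satisfy $\sum_k\delta_k\le\mm_g$. At $y=0$ we have $\Phi(Q)\le(N+X)(\log(N/\lambda)+X/N)$. So \eqref{X} gives
\begin{equation}\label{mg}
(\E\,\mm_g^2)^{1/2}\lesssim\mm,\qquad\E\,\mc{E}(Q(0))\lesssim\ee .
\end{equation}

\subsection{Proof of Proposition \ref{prop_poisson}}
We run the argument twice, with two choices of sets $\mc{S}_k\subset\R^d$.
\begin{itemize}
\item[(A)] For the bound involving $d^3\mm$, let $\mc{S}_k$ be the closed set of those $x$ for which $u_y(x,\cdot)$ vanishes somewhere in $I_k$.
\item[(B)] For the bound involving $\varepsilon^{-3}\ee$, where $\varepsilon>0$, let $\mc{S}_k=\R^d$.
\end{itemize}

\subsubsection*{Step 1: A delayed cutoff with memory}
Fix smooth $a,b:\R\to[0,1]$ such that $a=0$ on $(-\infty,3]$, $a=1$ on $[4,\infty)$, $b=1$ on $(-\infty,1]$ and $b=0$ on $[2,\infty)$. Put $\psi_k=\rho_k=0$ for $k\ge n$. For $k=n-1,\dots,-n$ define
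$$\widetilde\psi_k=T_{k,k+1}\psi_{k+1},\qquad\rho_k=\mathbf 1_{\mc{S}_k}\big[a(\sigma_k)^2(1-\widetilde\psi_k)-b(\sigma_k)^2\,\widetilde\psi_k\big],\qquad\psi_k=\widetilde\psi_k+\rho_k .$$
Then $0\le\psi_k\le1$ and $|\rho_k|\le1$. These functions are integrable, since $a(\sigma_k)$ has compact support. On $\mc{S}_k$ we have $\psi_k=1$ if $\sigma_k\ge4$, and $\psi_k=0$ if $\sigma_k\le1$. The cutoffs that we use are delayed by $L$ scales:
\begin{equation}\label{delay}
\chi_k=T_{k,k+L}\psi_{k+L}=\sum_{j\ge k+L}T_{k,j}\rho_j .
\end{equation}
Below, sums in $k$ and $j$ run over $[-n,n)$ unless otherwise indicated.

Let $G_k=h_k-\frac52W_k=W_k(\sigma_k-\frac52)$. Then $\rho_kG_k\ge\frac18|\rho_k|Q_k$, and
$$\int\rho_kG_k=\int\psi_kG_k-\int\psi_{k+1}G_{k+1}+\frac52\int\psi_{k+1}\big(T_{k,k+1}W_k-W_{k+1}\big).$$
Summing in $k$ and using $G_{-n}\le X_{-n}$, we get $\sum_k\int|\rho_k|Q_k\lesssim\mm_g$. Since $|\rho_j|\le1$ and $\sum_k\delta_k\le\mm_g$, it follows that
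\begin{equation}\label{P1}
\sum_j\int|\rho_j|\,T_{j-i,j}Q_{j-i}\lesssim(1+i)\,\mm_g\qquad\text{for all }i\ge0 .
\end{equation}

Fix $k$, and put $q_j=|\psi_j-T_{j,k+L}\psi_{k+L}|$ for $k\le j\le k+L$. Then $q_{k+L}=0$ and $q_j\le\min\{1,\,|\rho_j|+T_{j,j+1}q_{j+1}\}$. Hence
$$\int q_jQ_j\le\int|\rho_j|Q_j+\delta_j+\int q_{j+1}Q_{j+1}.$$
Iterating and then summing in $k$, we obtain
\begin{equation}\label{P2}
\sum_k\int|\psi_k-\chi_k|\,Q_k\lesssim L\,\mm_g .
\end{equation}
Note also that $\chi_{n-1}=0$, and that
\begin{equation}\label{P3}
\int\chi_{-n}|h_{-n}|\le\int X_{-n}+2\lambda\sum_j\int|\rho_j|\lesssim\mm_g .
\end{equation}

\subsubsection*{Step 2: Critical points}
Let $e_k=W_k-N_k$ and $R_k=e_k+\E[|\psi_k-\chi_k|Q_k]$. By Lemma \ref{lem_weight}(c) and \eqref{P2}, we have $\sum_k\int R_k\lesssim L\mm$. We claim that at every point $(x,y)$ with $y\in I_k$ and $u_y(x,y)=0$,
\begin{equation}\label{crit}
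\E[\chi_kh_-]\lesssim R_k,\qquad(|\nabla u|-\lambda)_+\lesssim\E[\chi_kh_+]+R_k .
\end{equation}

For $y\ge y_k$ define
\begin{equation}\label{w}
w(y)=T_{y-y_{k-1}}U_{k-1}=T_{y-y_k}W_k .
\end{equation}
If $y\in I_k$, then $P_{y-y_{k-1}}\le3P_{y_{k-1}}$ by \eqref{kernel}. Hence $N\le w\le3W_k$. By Cauchy--Schwarz and Lemma \ref{lem_weight}(d), we also have $|F-w\Theta_k|^2\le6we_k$. So $Y=h-w\sigma_k$ satisfies $\E Y^2\le6we_k$. Note that $x\in\mc{S}_k$ in both (A) and (B).

If $\sigma_k>1$, then $h_-\le(|Y|-w)_+\le Y^2/w$. If $\sigma_k\le1$, then $\psi_k=0$ and $|h|\le3|h_k|+w+Y^2/w\lesssim Q_k+Y^2/w$. This proves the first inequality in \eqref{crit}.

For the second, let $c>0$ be a small absolute constant. Since $|\nabla u|\le w$, we may assume that $e_k\le cw$ and $|\nabla u|>\lambda$. Then $N\ge(1-3c-\sqrt{6c})\,w\ge\frac45w$. As $u_y=0$, this gives $|\nabla u|\ge w/2$. So $h\ge5w$ with probability bounded below by an absolute constant, while $|Y|>w$ with probability at most $6c$. For small $c$, we conclude that with probability $\gtrsim1$ both $h\ge5w$ and $\sigma_k\ge4$. On this event $\psi_k=1$, and so
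$$|\nabla u|\le w\le\chi_kh_++3|\psi_k-\chi_k|Q_k .$$
This proves \eqref{crit}.

\subsubsection*{Step 3: Counting}
Let $S_k=\max_{y\in I_k}u(y)$. We apply Lemma \ref{lem_count} to the sequence formed by the triples $(u_k,S_k,u_{k+1})$ for $k=-n,\dots,n-1$, in this order. All three members of the $k$-th triple receive the weight $\chi_k$. We partition $\R^d$, independently of $g$, into sets on which $M=S_k$, and attach these sets to the rows $S_k$.

Suppose that a member $v$ of the $k$-th triple lies in a peak at $x$. Write $v(x)=u(x,y)$, where $y\in I_k$ is the corresponding endpoint or a maximizer. We claim that $u_y(x,y)=0$ unless $y=y_{\pm n}$. This is clear if $y$ is interior to $I_k$. If $y=y_i$ with $|i|<n$, then the peak contains $u_i$. Since $S_{i-1},S_i\ge u_i$, it contains these terms as well, so $y$ is a local maximum of $u(x,\cdot)$. This proves the claim. In the same way, a maximizer for $M(x)$ is either critical or equal to $y_{\pm n}$.

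At critical points we use \eqref{crit}. At the heights $y_{\pm n}$ we use \eqref{P3} and $\int(N_{\pm n}-\lambda)\le\mm$. Lemma \ref{lem_count} then gives
\begin{equation}\label{assembled}
\int(|\nabla M|-\lambda)_+\lesssim L\,\mm+\E\,\Sigma_1+\E\,\Sigma_2,
\end{equation}
where
$$\Sigma_1=\sum_k\int|\partial_g\chi_k|\int_{I_k}|u_y|\dd y\dd x,\qquad\Sigma_2=\sum_{k>-n}\int|\chi_k-\chi_{k-1}|\,Q_k .$$
In the remaining steps we write $j=k+i$ with $i\ge L$, and we put $r=y_j-y_k$ and $r'=y_j-y_{k-1}$. Then $y_j/2\le r\le y_j$ and $r'-r\le2^{-i}r$.

\subsubsection*{Step 4: The sum $\Sigma_2$}
By \eqref{delay},
$$\chi_{k-1}-\chi_k=T_{k-1,k+L-1}\,\rho_{k+L-1}+\sum_{i\ge L}(T_{r'}-T_r)\rho_j .$$
By \eqref{kernel}, the kernel of $T_{k-1,k+L-1}$ is at most twice that of $T_{k,k+L-1}$. So the first term contributes $\lesssim L\mm_g$ to $\Sigma_2$, by \eqref{P1}. The term with index $i$ contributes at most
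$$\Sigma_{2,i}=\sum_k\int|\rho_j|\;|P_{r'}-P_r|*Q_k .$$

In case (A) we use $|P_{r'}-P_r|\le d\,2^{-i}P_r$. With \eqref{P1} this gives $\Sigma_{2,i}\lesssim d\,i\,2^{-i}\mm_g$.

In case (B) we use $|P_{r'}-P_r|\le2^{1-i}P_r+P_r-P_{r'}$, which also follows from \eqref{kernel}. Put $v(y)=T_yQ_k$. By Lemma \ref{lem_ent} and the inequality $T_rQ_k\ge Q_j$,
\begin{align*}
\int|\rho_j|\,|v(r)-v(r')|&\le\int_r^{r'}\!\!\int\Big(\frac{|\rho_j|\,v}r+\frac{r\,v_y^2}v\Big)\dd x\dd y\\
&\lesssim2^{-i}\Big(\int|\rho_j|\,T_{k,j}Q_k+\mc{E}(Q_k)-\mc{E}(Q_j)\Big).
\end{align*}
Hence $\Sigma_{2,i}\lesssim i\,2^{-i}\big(\mm_g+\mc{E}(Q(0))\big)$.

By \eqref{mg}, we conclude that $\E\Sigma_2\lesssim L\mm+2^{-L/2}d\,\mm$ in case (A), and $\E\Sigma_2\lesssim L\mm+2^{-L/2}\ee$ in case (B).

\subsubsection*{Step 5: The sum $\Sigma_1$ in case (A)}
Fix $k$ and let $w$ be as in \eqref{w}. For $t\ge y_k$ we have $\nabla u(t)=T_{t-y_{k-1}}\nabla u_{k-1}$. Since $u_{yy}=-\dv\nabla u$, \eqref{kernel} gives
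$$|\nabla_{x,y}u_y|(x,t)\lesssim d\,w(x,t)/t\qquad\text{for }t\ge y_k .$$
If $\rho_j(z)\ne0$, then $u_y(z,y^*)=0$ for some $y^*\in I_j$. Starting from this point, move first horizontally and then vertically. For $y\in I_k$ this yields
$$|u_y(z+x,y)|\lesssim\frac{d\,|x|}{y_j}\int_0^1w(z+sx,y^*)\dd s+d\int_y^{y^*}w(z+x,t)\,\frac{\mathrm dt}t .$$
Multiply by $|\nabla P_r(x)|$ and integrate. By \eqref{kernel} and the semigroup property,
$$\int|\nabla P_r(x)|\,|u_y(z+x,y)|\dd x\lesssim\frac{d^2}{y_j}\Big(\int_0^1w(z,y^*+sr)\dd s+\int_y^{y^*}w(z,t+r)\,\frac{\mathrm dt}t\Big).$$
All heights on the right lie in $[y_j,3y_j]$. There $w(z,\cdot)\le6w(z,y_j)\le6T_{k,j}Q_k(z)$, again by \eqref{kernel}. So the right side is $\lesssim d^2\,i\,y_j^{-1}\,T_{k,j}Q_k(z)$. By \eqref{delay} and \eqref{P1},
$$\Sigma_1\lesssim|g|\,d^2\sum_{i\ge L}i^2\,2^{-i}\,\mm_g .$$
By \eqref{mg}, $\E\Sigma_1\lesssim2^{-L/2}d^3\mm$.

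\subsubsection*{Step 6: The sum $\Sigma_1$ in case (B)}
Now the $\psi_k$ are smooth. Differentiating their definition gives
$$|\partial_g\psi_k|\le T_{k,k+1}|\partial_g\psi_{k+1}|+C|\rho_k|^{1/2}|\partial_g\sigma_k| .$$
Therefore $|\partial_g\chi_k|\lesssim\sum_{j\ge k+L}T_{k,j}\big(|\rho_j|^{1/2}|\partial_g\sigma_j|\big)$. On $I_k$ we have $|u_y|\le N/\varepsilon\le3W_k/\varepsilon$. Also $y_k\,T_{k,j}W_k\le2^{-3i/4}y_jW_j$, by Lemma \ref{lem_weight}(b). Thus
$$\Sigma_1\lesssim\varepsilon^{-1}2^{-3L/4}\sum_j\int W_j\big(|\rho_j|+y_j^2(\partial_g\sigma_j)^2\big).$$
We have $W\partial_g\sigma=\partial_g^2u-\sigma\,\partial_gW$ and $\Delta u=-u_{yy}$. So \eqref{moments} gives
$$\E(W\partial_g\sigma)^2\lesssim\varepsilon^{-2}|\nabla_{x,y}F|^2+|\nabla W|^2 .$$
Apply Lemma \ref{lem_ent} to $F_{j-1}$ and to $U_{j-1}$, with both parameters equal to $y_{j-1}$. Since $T_{j-1,j}N_{j-1}\le W_j$ and $U_j\le W_j$, we get
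$$y_j^2\int\frac{|\nabla_{x,y}F|^2+|\nabla W|^2}{W}(y_j)\lesssim\mc{E}(F_{j-1})-\mc{E}(F_j)+\mc{E}(U_{j-1})-\mc{E}(U_j).$$
The right side telescopes to at most $2\ee$. Hence $\E\Sigma_1\lesssim2^{-L/2}\varepsilon^{-3}\ee$.

Inserting the results of Steps 4--6 in \eqref{assembled} completes the proof. \qed

\section{Proof of Theorems \ref{thm_heat} and \ref{thm_poisson} - Lower bounds}

\subsection{Preliminaries}
We shall use Hardy's inequality
\begin{equation}\label{hardy}
\frac{d-p}p\,\Big\|\frac v{|x|}\Big\|_p\le\|\nabla v\|_p\qquad(1\le p<d).
\end{equation}
It holds for Lipschitz functions $v=O(|x|^{-d})$, and in particular for the maximal functions of compactly supported Lipschitz functions. The next lemma lets us lower the dimension. The analogous monotonicity of the $L^p$-norm of the heat flow maximal operator appears in \cite{CiW}.

\begin{lemma}\label{lem_dim}
Let $d_0\le d$, and let $f\ge0$ be a compactly supported Lipschitz function on $\R^{d_0}$. Then $\|\nabla f^*\|_p\le\bH(p,d)\|\nabla f\|_p$ and $\|\nabla f^\star\|_p\le\bP(p,d)\|\nabla f\|_p$.
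\end{lemma}

\begin{proof}
Assume that $d_0<d$. Take $0\le\varphi\in C_c^\infty(\R^{d-d_0})$ with $\|\varphi\|_p=1$, and let $f_R(x,x')=f(x)\varphi(x'/R)$. The marginal of either kernel is the same kernel in dimension $d_0$. Hence $T_tf_R(x,Rx')\to T_tf(x)\varphi(x')$ as $R\to\infty$, uniformly for bounded $t$. For large $t$ both sides are uniformly small.

It follows that $f_R^*(x,Rx')\to f^*(x)\varphi(x')$ uniformly. The $x$-gradient of the left side has $L^p$-norm at most $\bH(p,d)\big(\|\nabla f\|_p+O(1/R)\big)$, and lower semicontinuity concludes the proof. The same argument applies to $f^\star$.
\end{proof}

\subsection{The lower bounds in part (i)}
Both maximal functions of $(1-|x|)_+$ on $\R$ equal $1$ at $x=0$ and are at most $\frac12$ at $x=1$. By Lemma \ref{lem_dim}, both constants are therefore always at least $\frac14$. By the same lemma, it now suffices to give a compactly supported Lipschitz example when $200\le d\le p'$.

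Let $B$ be the unit ball and $f=(1-d(|x|-1)_+)_+\ge\mathbf 1_B$. Then $\|\nabla f\|_p\le2d\,|B|^{1/p}$. Let $v$ be either maximal function of $f$. By \eqref{hardy}, H\"older's inequality and $2^{d/p'}\le2$,
\begin{equation}\label{ratio}
\frac{\|\nabla v\|_p}{\|\nabla f\|_p}\gtrsim\frac1{|B|}\int_{2B}v .
\end{equation}

The function $K_t*\mathbf 1_B/|B|$ is the density of $Z+\sqrt{2t}\,g$, where $Z$ is uniform in $B$ and independent of $g$. With respect to this density, $Y(x)=|x|^2-\frac d{d+2}$ has mean $2dt$. For $d^{-2}\le t\le d^{-1}$, its variance is
$$\operatorname{Var}|Z|^2+8t\,\E|Z|^2+8dt^2\le4d^{-2}+8t+8dt^2\le20t .$$

For the heat flow, let $t_j=10jd^{-3/2}$ for $1\le j\le\sqrt d/10$. The shells $\{|Y-2dt_j|<10/\sqrt d\}$ are disjoint and contained in $2B$. By Chebyshev's inequality, the integral of $K_{t_j}*\mathbf 1_B$ over the $j$-th shell is at least $\frac45|B|$. So the right side of \eqref{ratio} is $\gtrsim\sqrt d$.

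For the Poisson kernel, let $t_j=100\cdot5^jd^{-2}$ for those $j\ge0$ with $t_j\le1/(2d)$. There are $\gtrsim\log d$ such indices. The shells $\{dt_j<Y<5dt_j\}$ are disjoint and contained in $2B$. For every $t\in[t_j,2t_j]$, the integral of $K_t*\mathbf 1_B$ over the $j$-th shell is at least $\frac35|B|$. In the subordination formula
$$P_y=\int_0^\infty K_t\;\frac{y\,e^{-y^2/4t}}{2\sqrt\pi\,t^{3/2}}\dd t,$$
the weight of the interval $[y^2,2y^2]$ is a positive absolute constant. Taking $y=\sqrt{t_j}$ on the $j$-th shell, we see that the right side of \eqref{ratio} is $\gtrsim\log d$. \qed

\subsection{Proof of Theorem \ref{thm_heat}, part (iii)}
For $p\in\{2,\infty\}$, the bound $\bH(p,d)\le1$ is \cite[Theorem 1]{CS}. For the other exponents, Lemma \ref{lem_dim} allows us to work in $\R^2$.

\subsubsection*{The case $1\le p<2$}
Let $\alpha=(2-p)/p\in(0,1]$. The function $|x|^{-\alpha}$ is locally integrable and has positive Laplacian away from the origin. So $(K_t*|\cdot|^{-\alpha})(e_1)>1$ for some $t>0$.

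Put $f_{r,R}=\min\{(|x|^{-\alpha}-R^{-\alpha})_+,\,r^{-\alpha}\}$. By monotone convergence, there is $L>1$ such that $\gamma:=f_{1/L,L}^*(e_1)>1$. By scaling and monotonicity, $f_{1,R}^*(x)\ge\gamma|x|^{-\alpha}$ for $L\le|x|\le R/L$. Since $(\alpha+1)p=2$, inequality \eqref{hardy} gives
$$\|\nabla f_{1,R}^*\|_p^p\ge2\pi\alpha^p\gamma^p\log(R/L^2).$$
On the other hand, $\|\nabla f_{1,R}\|_p^p=2\pi\alpha^p\log R+O(1)$. Letting $R\to\infty$, we get $\bH(p,d)\ge\gamma>1$.

\subsubsection*{The case $2<p<\infty$}
Let $H=-\varphi*\log|\cdot|$, where $\varphi$ is the sum of two nonnegative smooth radial bumps of mass $1$ and radius $1$, centered at $(1,\pm2)$. Then $H$ is smooth, Lipschitz and superharmonic, and $\nabla H\in L^p$. It is harmonic near the origin, with $\nabla H(0)=(\frac25,0)$ and $\partial_1^2H(0)=-\frac6{25}$. Hence $\Delta_pH=\dv(|\nabla H|^{p-2}\nabla H)$ satisfies
$$\Delta_pH(0)=(p-2)\,|\nabla H(0)|^{p-2}\,\partial_1^2H(0)<0 .$$

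Choose a smooth $\beta\ge0$, supported near the origin, with $\Delta\beta(0)<0$. Take it so small that $v=H-\beta$ still satisfies $\Delta_pv<0$ on the support of $\beta$. Let $\bar v=\sup_{t>0}K_t*v$. Then $\bar v$ is Lipschitz and $v\le\bar v\le H$, so $\bar v-v$ vanishes outside the support of $\beta$. Moreover $\bar v(0)>v(0)$, because $\Delta v(0)>0$. By convexity,
$$\|\nabla\bar v\|_p^p-\|\nabla v\|_p^p\ge-p\int(\bar v-v)\,\Delta_pv>0 .$$

Finally, let $f_L=(v+L)_+$. This function has compact support, and $\|\nabla f_L\|_p\le\|\nabla v\|_p$. As $L\to\infty$, the functions $f_L^*-L=\sup_tK_t*\max\{v,-L\}$ decrease to $\bar v$. Indeed, at a given point $x$ the convolutions converge uniformly for bounded $t$. Large $t$ play no role, because $K_t*\max\{v,-L_0\}(x)\to-L_0<v(x)$ as $t\to\infty$, for a fixed large $L_0$. By lower semicontinuity, $\|\nabla\bar v\|_p\le\bH(p,d)\|\nabla v\|_p$. Therefore $\bH(p,d)>1$. \qed

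\end{document}
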